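\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ann}{\operatorname{Ann}}
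\newcommand{\inv}{^{-1}}
\newcommand{\st}{{}^{*}}

\begin{document}

\title[Moufang sets with abelian root groups]{Moufang sets with abelian root groups -- from inversions to Jordan algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that every proper {\em Moufang set} with abelian root groups is the projective line over a {\em Jordan division algebra}. We prove this conjecture in characteristic zero, and in all but finitely many positive characteristics, without any assumption on dimension or topology. As in Bertram's theory of Jordan geometries, we work with {\em inversions}, and we recognize the quadratic map of the algebra as the first order part of a quasi-translation. A Moufang set comes with no infinitesimals, so these have to be constructed: we show that a failure of the conjecture would produce a substitute for a valuation ring, called a {\em cut}, and that a cut supports enough differential calculus to prove the conjecture. As an application, in the same characteristics, every sharply $3$-transitive group with split point stabilizers lies between $\mathrm{PSL}_2(\bF)$ and $\mathrm{P\Gamma L}_2(\bF)$ for a commutative field $\bF$.
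\end{abstract}

\maketitle

\section*{Introduction}

In a division ring, addition and inversion together determine the product $aya$, by Hua's identity
\[
aya = a-\bigl(a\inv-(a-y\inv)\inv\bigr)\inv .
\]
The right hand side makes sense on any abelian group carrying an ``inversion''. To ask that it be additive in $y$ is a condition of a purely group theoretic nature: essentially, it says that translations and inversion generate a split $BN$-pair of rank one. The left hand side, however, has a second property: it is {\em quadratic in $a$}. The subject of this work is the question whether the first property implies the second.

\subsection{Moufang sets and Jordan algebras}
A {\em Moufang set} $\bM$, in the sense of Tits, is a set $\cX$ of at least three points with permutation groups $\bfT_x$, $x\in\cX$, called {\em root groups}. One requires that $\bfT_x$ fix $x$ and act simply transitively on $\cX\setminus\{x\}$, and that $g\bfT_xg\inv=\bfT_{gx}$ for all $g$ in the group generated by the root groups. If this group is not sharply $2$-transitive, then $\bM$ is called {\em proper}.

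De Medts and Weiss \cite{DW06} attached to every quadratic Jordan division algebra $A$ a Moufang set $\bM(A)$ on $A\cup\{\infty\}$, generated by the translations and by $x\mapsto -x\inv$. Its root groups are abelian. A central conjecture of the theory asserts that every proper Moufang set with abelian root groups arises in this way (see \cite{DS09}, Section 7.6, and \cite{Gr14, Gr24}). The root groups of such a Moufang set are known to be vector spaces over a prime field, whose characteristic is called the {\em characteristic} of $\bM$.

\begin{theoremA}
There is a prime $p_0\ge 5$ such that every proper Moufang set with abelian root groups, of characteristic $0$ or $p\geq p_0$, is isomorphic to $\bM(A)$ for a Jordan division algebra $A$.
\end{theoremA}

Jordan division algebras have been classified by Zelmanov \cite{Ze79}. Hence these Moufang sets come from division rings, division rings with involution, anisotropic quadratic forms and Albert division algebras.

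\begin{theoremB}
Let $\bfG$ be a sharply $3$-transitive group on $\cX$. Assume that a point stabilizer has a non-trivial abelian normal subgroup which is torsion-free or of prime exponent $p\geq p_0$. Then $\cX$ is the projective line over a commutative field $\bF$, and
$\mathrm{PSL}_2(\bF)\subset\bfG\subset\mathrm{P\Gamma L}_2(\bF)$.
\end{theoremB}

\subsection{Earlier work}
Segev \cite{Se09} proved that proper Moufang sets with abelian root groups are {\em special}. De Medts and Segev \cite{DS08} reduced the conjecture, in characteristic different from $2$ and $3$, to the statement that the Hua map $U_a$ is quadratic in $a$. We use both results.

The conjecture has been proved under various additional hypotheses. Among them are commutativity of the Hua maps (\cite{DW06}, in characteristic not $2$), and a realization at infinity of a locally finite tree (\cite{CD12, CG14}). The closest result to ours is due to Gr\"uninger \cite{Gr24}. In characteristic zero, it gives the conjecture when the root group is finite-dimensional over a field of endomorphisms commuting with the Hua maps. Extending work of Kerby, he also obtains the conclusion of Theorem B, in every characteristic other than $2$, when the associated nearfield is finite-dimensional over its kernel; the general case is recorded there as a conjecture. The idea of looking for infinitesimals in an ultrapower of the Moufang set is his. In \cite{Gr24} the infinitesimals are scalars, and finite dimension is what makes the Hua maps continuous.

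\subsection{Inversions and denominators}
Our guide is Bertram's work \cite{Be13}. There, a geometry is described by inversions $J^{xz}_a$, which fix $a$ and exchange $x$ and $z$. Products of inversions give translations and {\em quasi-translations}, and commuting these past each other produces linear maps, the {\em denominators}. The quadratic map of the Jordan structure then appears as the effect of a quasi-translation with infinitesimal parameter (loc.\ cit., Sections 3 and 9). For this last step it is assumed that the geometry admits scalar extensions by Weil algebras. We keep the mechanism, and show that for Moufang sets of characteristic zero no such assumption is needed.

\subsection{A model: the line over a valued field}
Let $O$ be a valuation ring of a field, with maximal ideal $\fm$, and let $0\ne\alpha\in\fm$. For $x\in O$, the quasi-translation with parameter $\alpha$ satisfies
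\[
(x\inv+\alpha)\inv\equiv x-x^2\alpha \pmod{\alpha^2O}.
\]
Thus $\alpha$, taken modulo $\alpha^2O$, can replace the generator of the dual numbers. Moreover, for $x\ne0$, we have $x\in O$ if and only if $x\inv\notin\fm$. This property of the two additive groups $O$ and $\fm$ does not mention products. We take it as the definition of a {\em cut}.

\subsection{Where the infinitesimals come from}
In the first part we construct cuts. The function $x\mapsto U_x\alpha$ is, up to affine terms, periodic in the direction $\alpha\inv$. Hence either it is quadratic, or a prime ideal in the group algebra of the translations yields a weak form of a cut (Theorem \ref{th:dichotomy}). Two ultrapowers improve this to a cut (Theorem \ref{th:cut}), and a third gives cuts that are invariant under finitely many prescribed Hua maps (Theorem \ref{th:invariant}). The construction is similar in spirit to the detection of valuations on fields by rigid elements (\cite{AEJ87}), but does not use that theory.

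In the second part we compute with these cuts. The parallelogram law for $a\mapsto U_a$ holds to first order (Theorem \ref{th:firstorder}). Therefore its defects generate a proper ideal in the algebra of Hua maps, and this forces them to vanish (Theorem \ref{th:exact}).

\subsection{What remains open}
Large characteristics are deduced from characteristic zero by an ultraproduct, and we obtain no numerical value for $p_0$. We do not settle the conjecture for the finitely many primes $p<p_0$. Characteristic zero is used in an essential way in Theorem \ref{th:dichotomy} and in Section \ref{sec:invariant}.

\begin{notation}
Maps act on the left. For a vector space $V$ we write $V^\times=V\setminus\{0\}$ and $\cX=V\cup\{\infty\}$. Affine bijections of $V$ are extended to $\cX$ by fixing $\infty$. The sign $\subset$ allows equality. A star, as in $\st V$, denotes an ultrapower (Appendix \ref{app:ultra}).
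\end{notation}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{FIRST PART: INVERSIONS AND CUTS}

\section{Hua spaces}\label{sec:hua}

\subsection{From Moufang sets to Hua spaces}

\begin{definition}
A {\em Hua space} is a vector space $V$ over a prime field $\K$, with an element $1\in V^\times$ and an involution $\iota:x\mapsto x\inv$ of $\cX$ exchanging $0$ and $\infty$, such that
\begin{enumerate}
\item[(H1)] $(tx)\inv=t\inv x\inv$ for $t\in\K^\times$ and $x\in V^\times$;
\item[(H2)] for each $a\in V^\times$, the {\em Hua map}
\begin{equation}\label{eq:U}
U_a(y):=a-\bigl(a\inv-(a-y\inv)\inv\bigr)\inv ,
\end{equation}
which is a permutation of $\cX$ fixing $0$ and $\infty$, is additive on $V$;
\item[(H3)] $U_1=\id$.
\end{enumerate}
We put $U_0:=0$ and define endomorphisms of $V$ by
\[
U_{x,y}:=U_{x+y}-U_x-U_y,\qquad
P(x,z):=U_{x+z}+U_{x-z}-2U_x-2U_z .
\]
\end{definition}

Let $\bM$ be a Moufang set with abelian root groups. Choose two points $0,\infty$, and identify $V:=\cX\setminus\{\infty\}$ with $\bfT_\infty$, acting by translations $t_a$. For $a\in V^\times$ there is a unique element $\mu_a\in\bfT_0t_a\bfT_0$ exchanging $0$ and $\infty$. One calls $\bM$ {\em special} if the $\mu_a$ commute with $x\mapsto -x$. The following is all we need from the literature on Moufang sets; see also \cite{DS09}.

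\begin{theorem}[De Medts, Segev, Weiss]\label{th:known}
Let $\bM$ be a Moufang set with abelian root groups.
\begin{enumerate}
\item If $\bM$ is proper, then it is special {\rm (\cite{Se09})}.
\item If $\bM$ is special, then $V$ is a vector space over a prime field $\K$. For any choice of $1\in V^\times$, the map $x\inv:=-\mu_1(x)$ makes it a Hua space, with $U_a=\mu_a\mu_1$ {\rm (\cite{DW06}, Theorem 3.2; \cite{DS08}, Proposition 4.6 and Section 5)}.
\item If, moreover, $\operatorname{char}\K\neq2,3$ and $(x,y)\mapsto U_{x,y}$ is biadditive, then $A=(V,U,1)$ is a Jordan division algebra, and $\bM\cong\bM(A)$ {\rm (\cite{DS08}, 5.12)}.
\end{enumerate}
\end{theorem}

For maps into a vector space of characteristic not $2$, the parallelogram law implies that the polarization is biadditive (\cite{JvN35}). So our goal is the following statement, whose proof is completed in Section \ref{sec:main}.

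\begin{theorem}[Parallelogram law]\label{th:main}
In every Hua space over $\Q$ we have $P(x,z)=0$ for all $x,z$.
\end{theorem}

Most identities in the rest of this section can be found, in some form, in \cite{DW06, DS08}. We derive them from the axioms.

\subsection{Inversions}
Let $V$ be a Hua space and $a\in V^\times$. In the notation of \cite{Be13}, consider the involutions
$J^{0a}_\infty(y)=a-y$ and $J^{a\infty}_0(y)=(a\inv-y\inv)\inv$ of $\cX$. Then
\[
J_a:=J^{0a}_\infty\,J^{a\infty}_0\,J^{0a}_\infty=U_a\,\iota
\]
is an involution fixing $a$ and exchanging $0$ and $\infty$. Let $\bfS$ be the group of all linear bijections $g$ of $V$ such that $g^\sharp:=\iota g\iota$ is linear.

\begin{lemma}[Distributivity]\label{la:distr}
For $g\in\bfS$ and $y\in V$ we have $U_{gy}=gU_y(g^\sharp)\inv$. For $a\in V^\times$ and $t\in\K$ we have $U_a\in\bfS$ and
\[
U_aa\inv=a,\qquad U_a^\sharp=U_a\inv=U_{a\inv},\qquad U_{U_ay}=U_aU_yU_a,\qquad U_{ta}=t^2U_a .
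\]
In particular, $1\inv=1$.
\end{lemma}

\begin{proof}
The definition gives $gJ_yg\inv=J_{gy}$ for $y\ne0$, which is the first claim. From $J_a(a)=a$ and $J_a^2=\id$ we get $U_aa\inv=a$ and $U_a^\sharp=U_a\inv$. The first claim, for $g=U_a$ and $g=t\,\id$, gives the last two identities. Taking $y=a\inv$ in $U_{U_ay}=U_aU_yU_a$ yields $U_{a\inv}=U_a\inv$.
\end{proof}

\subsection{Change of unit}\label{ssec:unit}
For $e\in V^\times$, replace $\iota$ by $J_e=U_e\iota=\iota U_e\inv$. Since $U_e$ is additive, this changes none of the maps $J_a$. Hence $(V,J_e,e)$ is again a Hua space, with Hua maps $U_aU_e\inv$. The validity of $P=0$ is not affected by this {\em change of unit}.

\subsection{Quasi-translations and denominators}
For $\alpha\in V$ define the {\em quasi-translation} $q_\alpha(x):=(x\inv+\alpha)\inv$, a permutation of $\cX$. Then $q_\alpha q_\beta=q_{\alpha+\beta}$, and $gq_\alpha=q_{g^\sharp\alpha}\,g$ for $g\in\bfS$. Putting $y=(a+b)\inv$ in (\ref{eq:U}) gives
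\begin{equation}\label{eq:hua}
(a\inv+b\inv)\inv=a-U_a(a+b)\inv\qquad(a\in V^\times,\ b\in\cX).
\end{equation}
We shall use this in three forms:
\begin{align}
q_\alpha(x)&=x-U_x\,q_x(\alpha)&&(x,\alpha\in V),\label{eq:q}\\
(w+y)\inv&=w\inv-U_w\inv q_{w\inv}(y)&&(w\in V^\times,\ y\in\cX),\label{eq:shift}\\
U_{x+a}\,a\inv&=U_x\,a\inv+2x+a&&(x\in V,\ a\in V^\times).\label{eq:period}
\end{align}
The first two are substitutions. The third is obvious for $x\in\{0,-a\}$. Otherwise it follows from the symmetry of the left hand side of (\ref{eq:hua}), applied to the pair $(x+a,-x)$.

For $x\in V$ and $\alpha\in V^\times$ with $x+\alpha\inv\neq0$, define the {\em denominator}
\[
D(x,\alpha):=\bigl(U_{x+\alpha\inv}U_\alpha\bigr)\inv\in\bfS .
\]
The next lemma is an instance of the triple decomposition of \cite{Be13}, Section 3.

\begin{lemma}[Addition formula]\label{la:add}
With $D=D(x,\alpha)$ we have, for all $y\in\cX$,
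\begin{equation}\label{eq:add}
q_\alpha(x+y)=q_\alpha(x)+D\,q_{q_x(\alpha)}(y).
\end{equation}
If $y\in V$ and $x+y+\alpha\inv\ne0$, then
\begin{equation}\label{eq:D}
Dy-y=U_x\,q_x(\alpha)-U_{x+y}\,q_{x+y}(\alpha)+DU_y\,q_{x+y}(\alpha).
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{eq:hua}), $q_\alpha(v)=\alpha\inv-U_\alpha\inv(v+\alpha\inv)\inv$ for $v\in\cX$. Take $v=x+y$ and apply (\ref{eq:shift}) with $w=x+\alpha\inv$. Since $w\inv=q_x(\alpha)$, we get (\ref{eq:add}). Expanding its three quasi-translations by (\ref{eq:q}) gives (\ref{eq:D}).
\end{proof}

\begin{lemma}\label{la:three}
For $x,y\in V^\times$,
\begin{align}
U_{x\inv+y\inv}&=U_x\inv U_{x+y}U_y\inv,\label{eq:three}\\
U_{x+y}U_y\inv U_x&=U_xU_y\inv U_{x+y}.\label{eq:comm}
\end{align}
\end{lemma}

\begin{proof}
We may assume $x+y\ne0$. Put $\alpha=y\inv$ and $w=x\inv+\alpha\neq0$. Using (\ref{eq:shift}) twice, we find $\beta\in V$ such that, for all $z\in\cX$,
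\[
q_\alpha(x+z)=\bigl(w-U_x\inv q_{x\inv}(z)\bigr)\inv=q_\alpha(x)+U_w\inv U_x\inv q_\beta(z).
\]
A product $gq_\beta$, with $g$ a linear bijection, sends $-\beta\inv$ to $\infty$, so it determines $\beta$ and $g$. Comparison with (\ref{eq:add}) gives $U_w\inv U_x\inv=D(x,\alpha)$, which is (\ref{eq:three}). The left hand side of (\ref{eq:three}) is symmetric. Using this for the pair $(x+y,-x)$, and inverting, we get (\ref{eq:comm}).
\end{proof}

\begin{lemma}[Exchange formula]\label{la:exchange}
For $z,\alpha\in V^\times$ with $z\neq\pm\alpha\inv$, the following denominators are defined, and
\[
D(-U_z\alpha,\alpha)=D(z,\alpha)\,D(-z,\alpha)=D(z,-U_\alpha z).
\]
\end{lemma}

\begin{proof}
Put $w=\alpha\inv$. By (\ref{eq:hua}) and (\ref{eq:period}),
\[
\bigl((w+z)\inv+(w-z)\inv\bigr)\inv=w+z-\tfrac12U_{w+z}w\inv=\tfrac12(w-U_z\alpha).
\]
Hence $w-U_z\alpha\ne0$, and (\ref{eq:three}) gives $U_{w-U_z\alpha}=U_{w-z}U_\alpha U_{w+z}$. This is the first equality. Exchanging $z$ and $w$ gives $U_{z-U_wz\inv}=U_{w-z}U_z\inv U_{w+z}$, so that
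\[
D(z,-U_\alpha z)\inv=U_{w-z}\,\bigl(U_z\inv U_{w+z}U_\alpha\bigr)\,U_zU_\alpha .
\]
By (\ref{eq:three}), the bracket equals $U_\alpha U_{w+z}U_z\inv$. This proves the second equality.
\end{proof}

\section{Precuts}\label{sec:precut}

In Sections \ref{sec:precut}--\ref{sec:exact}, $V$ is a Hua space over $\Q$, and subspaces are $\Q$-subspaces.

\subsection{A duality for subspaces}
For a subspace $W\subset V$ let
\[
W^\perp:=\operatorname{span}\{x\inv\mid x\in V\setminus W\}.
\]
This operation reverses inclusions, and $W^{\perp\perp}\subset W$. Hence $W^{\perp\perp\perp}=W^\perp$. For $g\in\bfS$ we have $(gW)^\perp=g^\sharp W^\perp$.

\begin{definition}
A {\em precut} is a subspace $N=N^{\perp\perp}$ such that $N\ne V$ and $N^\perp\ne V$. It is a {\em cut} if, for all $x\in V^\times$,
\[
x\in N\iff x\inv\notin N^\perp .
\]
\end{definition}

Both classes are stable under $\perp$ and under $\bfS$. A change of unit replaces $W^\perp$ by $U_eW^\perp$, and so preserves both classes. If $N,N'$ are proper subspaces such that $x\in N\Leftrightarrow x\inv\notin N'$ for all $x\in V^\times$, then $N$ is a cut and $N^\perp=N'$.

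\begin{lemma}[Reflection of precuts]\label{la:reflect}
If $N$ is a precut and $a\in V\setminus N$, then $N\subset U_aN^\perp$.
\end{lemma}

\begin{proof}
The space $N=N^{\perp\perp}$ is spanned by elements $b\in V^\times$ with $b\inv\notin N^\perp$. For such $b$, (\ref{eq:U}) gives
\[
U_a\inv b=a\inv-\bigl(a-(a\inv-b\inv)\inv\bigr)\inv .
\]
As $a\inv\in N^\perp$, we have $a\inv-b\inv\notin N^\perp$, so the inverse of this element lies in $N$. The large bracket therefore lies outside $N$, and its inverse lies in $N^\perp$. Thus $U_a\inv b\in N^\perp$.
\end{proof}

\subsection{Existence of precuts}

\begin{theorem}[Dichotomy]\label{th:dichotomy}
If $P$ does not vanish identically, then $V$ has a precut.
\end{theorem}

\begin{proof}
The group algebra $R=\Q[V]$ acts on the space of all maps $F:V\to V$ by $(T_aF)(x)=F(x+a)$. It also acts on the quotient of this space by the affine maps. Let $f_\alpha$ be the class of $F_\alpha:x\mapsto U_x\alpha$ in the quotient. It depends linearly on $\alpha$, so (H1) and (\ref{eq:period}) give
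\begin{equation}\label{eq:kill}
(T_{ta}-1)f_{a\inv}=0\qquad(a\in V^\times,\ t\in\Q).
\end{equation}

Suppose first that, for all $a,\alpha\in V$, some power of $T_a-1$ annihilates $f_\alpha$. Then some power annihilates $F_\alpha$, and $n\mapsto U_{x+na}\alpha$ is a polynomial on $\Z$, with coefficients in $V$. Replacing $a$ by $a/d$ for $d=1,2,\dots$, we see that $\varphi(t)=U_{x+ta}\alpha$ is a polynomial on $\Q$. So is $\psi(t)=U_{a+tx}\alpha$. Since $\varphi(t)=t^2\psi(1/t)$ for $t\neq0$, the degree of $\varphi$ is at most two, and its coefficient of $t^2$ is $\psi(0)=U_a\alpha$. Hence $P(x,a)\alpha=0$ for all $x,a,\alpha$, contrary to our assumption.

Thus there are $a,\alpha$ such that $T_a-1$ is not in the radical of the ideal $\Ann f_\alpha$. Choose a prime ideal $\fp\supset\Ann f_\alpha$ with $T_a-1\notin\fp$, and put
\[
W=\{x\in V\mid T_{tx}-1\in\fp\text{ for all }t\in\Q\},\qquad
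W'=\{\beta\in V\mid\Ann f_\beta\not\subset\fp\}.
\]
These are subspaces, the second because $\fp$ is prime. They are proper, since $a\notin W$ and $\alpha\notin W'$. By (\ref{eq:kill}), $x\notin W$ implies $x\inv\in W'$. So $N:=W^\perp$ satisfies $N\subset W'$, $N^\perp\subset W$ and $N^{\perp\perp}=N$.
\end{proof}

\section{From precuts to cuts}\label{sec:cut}

\subsection{Ladders}
Let $N$ be a precut with $1\notin N$, so that $1\in N^\perp$. Let $c\in V\setminus N^\perp$. The {\em ladder} of $(N,c)$ consists of the precuts
\[
N_k:=U_c^kN,\qquad N_k^+:=U_c^kN^\perp\qquad(k\in\Z).
\]
Lemma \ref{la:reflect} gives $N\subset N^\perp\subset U_cN$. Therefore
\begin{equation}\label{eq:ladder}
N_k\subset N_k^+\subset N_{k+1},\qquad (N_k^+)^\perp=N_{-k}.
\end{equation}
The next lemma says that the Hua map of an element close to $1$ cannot move a rung of the ladder too far.

\begin{lemma}[Bounded distortion]\label{la:distortion}
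If $n\ge1$ and $a\in V\setminus N_{2n}^+$, then
\[
U_{1+a\inv}N_n\subset N_{2n}^+ .
\]
\end{lemma}

\begin{proof}
Put $z=U_c^n1$. Then $z\in N_n^+\setminus N_n$ and $U_z=U_c^{2n}$. Since $1,z\in N_{2n}^+$, the elements
\[
u=a\inv,\qquad u'=(a+1)\inv=q_1(u),\qquad u''=(a+1+z)\inv=q_{1+z}(u)
\]
lie in $N_{-2n}\subset N$. In particular $U_zu''\in N$ and $1+u\notin N$. Moreover $1+z\notin N^\perp$, so that $(1+z)\inv\in N$, and by (\ref{eq:hua}),
\[
f:=(1+z\inv)\inv=1-(1+z)\inv\notin N .
\]
Put $g=U_{1+u}$. By Lemma \ref{la:reflect}, both $g\inv$ and $U_f\inv$ map $N$ into $N^\perp$. By (\ref{eq:three}), $D(1,u)=g\inv$ and $U_{1+z}=U_f\inv U_z$. Hence (\ref{eq:D}) reads
\[
g\inv z-z=u'-U_f\inv U_zu''+g\inv U_zu'' ,
\]
and the right hand side lies in $N^\perp\subset N_n$. Thus $z$ does not belong to the precut $M:=gN_n$. On the other hand, $M\supset gN^\perp\supset N$. Applying Lemma \ref{la:reflect} to $M$, we obtain
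\[
M\subset U_zM^\perp\subset U_zN^\perp=N_{2n}^+ .\qedhere
\]
\end{proof}

\subsection{Passing to ultrapowers}

\begin{lemma}[Small precuts]\label{la:small}
If $V$ has a precut $N$ with $1\notin N$, then $\st V$ has a precut $I$ such that $x\inv\notin I$ for all non-zero $x\in I$.
\end{lemma}

\begin{proof}
Choose a ladder through $N$, and put
\[
O=\bigcup_{k\in\Z}\st N_k,\qquad B=\{a\inv\mid a\in\st V\setminus O\},\qquad I=O^\perp=\operatorname{span}B .
\]
Then $O$ is a proper subspace containing $1$, and $B\subset O$ by (\ref{eq:ladder}). So $I$ and $I^\perp$ lie in $O$, and $I$ is a precut. The set $B$ is stable under $\Q^\times$, and under $q_x$ for all $x\in O$.

\smallskip\noindent
{\em Step 1: $U_{1+u}O=O$ for $u\in B$.}
Lemma \ref{la:distortion}, applied componentwise for each $n$, gives $U_{1+u}O\subset O$. By (\ref{eq:q}), $(1+u)\inv=1-q_1(u)\in1+B$. So the same inclusion holds for $U_{1+u}\inv$.

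\smallskip\noindent
{\em Step 2: $D(v,u)I=I$ for $u,v\in B$.}
Consider
\[
C=\{x\in O\mid U_{a+x}\inv O=U_a\inv O\text{ for all }a\in\st V\setminus O\}.
\]
This is a subspace. By Lemma \ref{la:distr}, it is stable under every $g\in\bfS$ with $gO=O$. It contains $1$, by Step 1 and the identity $U_{a+1}U_a\inv=U_{1+a\inv}$. By Step 1 again, and by (\ref{eq:period}), it contains
\[
U_{1+v}1-U_{1-v}1=4v\qquad(v\in B).
\]
Thus $B\subset C$, which means that $D(v,u)O=O$ for all $u,v\in B$. It follows that $D(u,v)^\sharp B=B$ for all $u,v\in B$. But (\ref{eq:three}) gives
\[
D(u,v)^\sharp=U_vU_{u+v\inv}=U_{v+u\inv}U_u=D(v,u)\inv .
\]
So $D(v,u)$ preserves $B$, and hence its span $I$.

\smallskip\noindent
{\em Step 3: $q_u(I)\subset I$ for $u\in B$.}
Every element of $I$ is a finite sum of elements of $B$. We use induction on the number of terms, for all $u$ at once, starting from $q_u(0)=0$. If $v\in B$ and the claim holds for $y$, then, since $q_u(v)$ and $q_v(u)$ lie in $B$, (\ref{eq:add}) and Step 2 give
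\[
q_u(v+y)=q_u(v)+D(v,u)\,q_{q_v(u)}(y)\in I .
\]

By composition, $q_\alpha(I)\subset I$ for all $\alpha\in I$. If a non-zero $x$ and its inverse were both in $I$, we would get $\infty=q_{-x\inv}(x)\in I$, which is absurd.
\end{proof}

\begin{theorem}[Existence of cuts]\label{th:cut}
If $V$ has a precut, then the iterated ultrapower $\st(\st V)$ has a cut.
\end{theorem}

\begin{proof}
After a change of unit, the precut does not contain $1$. Let $I$ be as in Lemma \ref{la:small}. Then $1\notin I$, so there is a ladder $(I_k,I_k^+)$ through $I$ in $\st V$. Let $x\in\st V$ be non-zero. If $x\in I_k$, then $x\inv\notin I_{-k}$, because $(U_c^ky)\inv=U_c^{-k}y\inv$. If $x\notin I_{k+1}$, then $x\inv\in I_{-k}$, by (\ref{eq:ladder}). Hence the proper subspaces $O=\bigcup_k\st I_k$ and $O'=\bigcap_k\st I_k$ of $\st(\st V)$ satisfy $x\in O\Leftrightarrow x\inv\notin O'$ for all $x\ne0$.
\end{proof}

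\section{Invariant cuts}\label{sec:invariant}

A Hua map may send a cut to one that is not comparable with it. We show that finitely many Hua maps are nevertheless dominated by a single one, belonging to a generic linear combination.

\subsection{Cuts along a line}

\begin{lemma}[Inverse of a coset]\label{la:coset}
Let $N$ be a cut. Then $q_\beta(N)=N$ for all $\beta\in N^\perp$, and for $a\in V\setminus N$ we have
\begin{equation}\label{eq:coset}
(a+N)\inv=a\inv+U_a\inv N .
\end{equation}
Consequently, $U_{a+x}\inv N=U_a\inv N$ and $U_{a+x}N^\perp=U_aN^\perp$ for all $x\in N$.
\end{lemma}

\begin{proof}
The set $\iota(N)=\cX\setminus N^\perp$ is stable under translation by $N^\perp$. This is the first claim, and (\ref{eq:coset}) follows from it by (\ref{eq:shift}). Thus $U_a\inv N$ depends only on the coset $a+N$, and so does $(U_a\inv N)^\perp=U_aN^\perp$.
\end{proof}

Fix a cut $N$. For $y\in V$ define a cut $\phi(y)$ by
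\[
\phi(y)=U_yN^\perp\quad\text{if }y\notin N,\qquad\phi(y)=N\quad\text{if }y\in N .
\]
Then $\phi(y)$ always contains both $N$ and $U_yN^\perp$. For $y\notin N$ this is Lemma \ref{la:reflect}. For non-zero $y\in N$, apply that lemma to $N^\perp$ and $y\inv$.

\begin{lemma}[Three points]\label{la:line}
Let $y_0,y_1,y_2$ be distinct points of an affine $\Q$-line $\ell\subset V$. For every $y\in\ell$ there is $i\in\{0,1,2\}$ with $\phi(y)\subset\phi(y_i)$.
\end{lemma}

\begin{proof}
Write $\ell=y_0+\Q e$. Suppose that $y_0,e$ are linearly dependent modulo $N$. Then either $\ell\subset N$, or at most one point of $\ell$ lies in $N$ and $\phi$ is constant on the other points, by Lemma \ref{la:coset}. In both cases the claim is clear.

Now let $y_0,e$ be independent modulo $N$. For $y\in\ell$ put $M(y)=U_y\inv N=\phi(y)^\perp$. By (\ref{eq:coset}), an element $\alpha\in V$ lies in $M(y)$ if and only if $q_\alpha(y)\in y+N$.

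Let $0\ne\alpha\in M(y_0)\cap M(y_1)\cap M(y_2)$. Then $q_\alpha(y_0)\in y_0+N$. In particular $q_\alpha(y_0)\neq\infty$, so $D=D(y_0,\alpha)$ is defined. With $\beta=q_{y_0}(\alpha)$ and $t\in\Q^\times$, the addition formula (\ref{eq:add}) gives
\[
\bigl(q_\alpha(y_0+te)-q_\alpha(y_0)\bigr)\inv=D^\sharp(t\inv e\inv+\beta).
\]
We have $\alpha\in M(y_0+te)$ if and only if the difference on the left lies in $te+N$. By (\ref{eq:coset}), this is equivalent to
\[
D^\sharp(t\inv e\inv+\beta)-t\inv e\inv\in U_e\inv N .
\]
This condition is affine in $t\inv$. It holds for two values of $t$, hence for all. Thus $\bigcap_iM(y_i)\subset M(y)$ for all $y\in\ell$.

All these subspaces are cuts, so inverting their complements gives $\phi(y)\subset\bigcup_i\phi(y_i)$. A $\Q$-vector space contained in a finite union of subspaces is contained in one of them.
\end{proof}

\subsection{Generic elements}
Let $Y\subset V$ be a finite-dimensional subspace. Call a proper subset of $Y$ {\em thin} if it has finite intersection with each affine line that it does not contain. Proper subspaces are thin. A union of two thin sets is thin: to see that it is proper, take a point outside each of them, and consider a line through these points.

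\begin{lemma}[Generic domination]\label{la:generic}
Let $N$ be a cut with $Y\not\subset N$. There is a cut $\sigma(N)$ such that $U_yN^\perp\subset\sigma(N)$ for all $y\in Y$, with equality for all $y$ outside a thin set.
\end{lemma}

\begin{proof}
By Lemma \ref{la:line}, for a point $y$ of a line $\ell$,
\begin{equation}\label{eq:almost}
\phi(y)\subset\phi(y')\quad\text{for all but at most two }y'\in\ell .
\end{equation}
Hence the family $\phi(y)$, $y\in Y$, is directed by inclusion. Fix a basis of $Y$. Let $\sigma(N)$ be a member of the family that contains $\phi(y)$ for the finitely many $y$ with all coordinates in $\{0,1,2\}$. Letting one coordinate after another vary over $\Q$, Lemma \ref{la:line} shows that $\phi(y)\subset\sigma(N)$ for all $y\in Y$. By (\ref{eq:almost}), the set where $\phi\ne\sigma(N)$ is thin, and so is its union with $Y\cap N$.
\end{proof}

\begin{theorem}[Invariant cuts]\label{th:invariant}
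Assume that $V$ has a cut, and let $S\subset V^\times$ be finite. Then $\st V$ has a cut $O$ containing $1$, and a non-zero element $\alpha\in O^\perp$, such that
\[
U_yO=O\quad\text{and}\quad U_y(U_\alpha O)=U_\alpha O\qquad\text{for all }y\in S .
\]
\end{theorem}

\begin{proof}
Let $N$ be a cut. Exactly one of $N,N^\perp$ contains $1$, so we may assume $1\notin N$. Then $N\subset N^\perp$. Choose a finite-dimensional subspace $Y\not\subset N^\perp$ containing $1$, $S$ and $S\inv$.

For a cut $L\supset N$ we have $Y\not\subset L^\perp$, and we put $\theta(L)=\sigma(L^\perp)$. This cut contains $U_yL$ for all $y\in Y$, and in particular it contains $L$. So we may define, for $k\ge0$,
\[
N_k=\theta^k(N),\quad N_k^+=\theta^k(N^\perp),\quad N_{-k}=(N_k^+)^\perp,\quad N_{-k}^+=N_k^\perp .
\]
Then
\begin{equation}\label{eq:step}
U_yN_k\subset N_{k+1}\qquad(0\ne y\in Y,\ k\in\Z).
\end{equation}
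For $k\ge0$ this holds by definition. For $k<0$ it follows by applying $\perp$ to $U_yN^+_{-k-1}\subset N^+_{-k}$.

For each $n\geq1$, by avoiding finitely many thin sets, we find $c_n\in Y\setminus N^\perp$ such that $U_{c_n}L=\theta(L)$ for $L=N_k$ and $L=N_k^+$, $0\le k<3n$. Then
\[
N_k=U_{c_n}^kN,\qquad N_k^+=U_{c_n}^kN^\perp\qquad(|k|\le3n).
\]
In particular, (\ref{eq:ladder}) holds for all $k$. Since the $N_k$ are cuts, $O:=\bigcup_k\st N_k$ is a cut containing $1$, and $O^\perp=\bigcap_k\st N_k$.

Put $\alpha_n=U_{c_n}^{-n}1\in N^+_{-n}$. The class $\alpha$ of the sequence $(\alpha_n)$ is a non-zero element of $O^\perp$. As $U_{\alpha_n}=U_{c_n}^{-2n}$, we have $U_{\alpha_n}N_k=N_{k-2n}$ for $n\ge|k|$. Thus $U_\alpha O$ consists of the classes of those sequences $(x_n)$ for which there is $k\in\Z$ with $x_n\in N_{k-2n}$ for almost all $n$. By (\ref{eq:step}), $U_y$ maps $O$ and $U_\alpha O$ into themselves for all $y\in Y$. For $y\in S$, the same is true of $U_y\inv=U_{y\inv}$.
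\end{proof}

\section*{SECOND PART: THE JORDAN ALGEBRA}

We now have an infinitesimal $\alpha$, together with a space $U_\alpha O$ of terms of second order. They take over the part played in \cite{Be13} by the dual numbers.

\section{The parallelogram law to first order}

\begin{theorem}[First order law]\label{th:firstorder}
Let $O$ be a cut containing $1$, let $0\neq\alpha\in O^\perp$, and put $\fn=U_\alpha O$. Then $\alpha\notin\fn$. Assume that $x,z\in V$ satisfy $U_yO=O$ and $U_y\fn=\fn$ for $y\in\{x,z,x+z,x-z\}$. Then
\[
P(x,z)\alpha\in\fn .
\]
\end{theorem}

\begin{proof}
Put $\fm=O^\perp$ and $w=\alpha\inv$. Since $U_\alpha\inv\alpha=w\notin O$, we have $\alpha\notin\fn$. Lemma \ref{la:reflect}, applied to $w\notin O$ and to $1\notin\fm$, gives $\fn\subset\fm\subsetneq O$. Hence $O\subset\fn^\perp$.

Let $y$ be one of the four given elements. Then $y\ne0$ and $U_y\fm=(U_y\inv O)^\perp=\fm$. If $y\notin O$, Lemma \ref{la:reflect} would give $O\subset\fm$. So $y\in O$. Likewise $y\inv\in O$, that is, $y\notin\fm$.

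All congruences below are modulo $\fn$. For any $y\in O$, Lemma \ref{la:coset} gives $q_\alpha(y)\in O$. By (\ref{eq:q}), and by the same lemma for the cut $\fn$,
\begin{equation}\label{eq:first}
q_y(\alpha)=\alpha-U_\alpha q_\alpha(y)\equiv\alpha,\qquad q_y(\fn)=\fn\qquad(y\in O).
\end{equation}
We shall apply (\ref{eq:D}) only with arguments in $O$ and with a non-zero parameter in $\fm$, so its hypotheses will always be satisfied.

\smallskip\noindent
{\em Step 1: denominators preserve $\fn$.}
Let $y\in\{x,z,-z\}$. The map $D(y,\alpha)\inv=U_{y+w}U_w\inv$ preserves $O$, by Lemma \ref{la:coset}. By (\ref{eq:comm}), it commutes with $U_yU_\alpha$, which maps $O$ onto $\fn$. Hence $D(y,\alpha)\fn=\fn$.

\smallskip\noindent
{\em Step 2: reduction to one denominator.}
Put $D=D(x,\alpha)$, $a=-U_z\alpha$ and $b=U_x\alpha$. Adding the identities (\ref{eq:D}) for $y=z$ and $y=-z$, and using (\ref{eq:first}), we get
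\[
0\equiv2U_x\alpha-U_{x+z}\alpha-U_{x-z}\alpha+2DU_z\alpha .
\]
That is, $P(x,z)\alpha\equiv2(a-Da)$. It remains to show $Da\equiv a$.

\smallskip\noindent
{\em Step 3: symmetry of addition.}
The elements $a,b$ lie in $\fm$, and $U_aO=U_bO=\fn$, because $U_a=U_zU_\alpha U_z$ and $U_b=U_xU_\alpha U_x$. Put $E=D(a,\alpha)$. By Lemma \ref{la:exchange} and Step 1, $E\fn=\fn$. Now (\ref{eq:D}), for the pairs $(x,a)$ and $(a,x)$, gives
\[
Da-a\equiv b-U_{x+a}\,q_{x+a}(\alpha),\qquad Ex-x\equiv Eb-U_{x+a}\,q_{x+a}(\alpha).
\]
Subtracting, we obtain
\[
Da-a\equiv(Ex-x)-(Eb-b).
\]

\smallskip\noindent
{\em Step 4: $E$ is trivial to first order.}
By Lemma \ref{la:exchange}, $E=D(z,\beta)$ with $\beta=-U_\alpha z\in\fn$. So, for $y\in O$,
\[
Ey-y=U_z\,q_z(\beta)-U_{z+y}\,q_{z+y}(\beta)+EU_y\,q_{z+y}(\beta).
\]
By (\ref{eq:first}), it follows that $Ey\equiv y$ whenever $U_y$ and $U_{z+y}$ map $\fn$ into itself. For $y=x$ this holds by assumption. For $y=b$ we have $U_b\fn\subset U_bO=\fn$. Lemma \ref{la:coset}, for the cut $\fm$, gives $U_{z+b}O=U_zO=O$. Hence, by (\ref{eq:comm}),
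\[
U_{z+b}\fn=U_{z+b}U_z\inv U_bO=U_bU_z\inv U_{z+b}O=\fn .
\]
Thus $Ex\equiv x$ and $Eb\equiv b$, and so $Da\equiv a$.
\end{proof}

\section{From first order to an exact identity}\label{sec:exact}

Let $\cR$ be the $\Q$-algebra of endomorphisms of $V$ generated by all $U_y$. Let $\cP$ be its left ideal generated by all $P(x,z)$. For $y\ne0$ we have
\[
P(x,z)U_y=U_{y\inv}P(U_yx,U_yz),
\]
so $\cP$ is a two-sided ideal.

\begin{theorem}[Properness of the defect ideal]\label{th:proper}
If $V$ has a cut, then $\cP\ne\cR$.
\end{theorem}

\begin{proof}
Suppose $\id=\sum_ir_iP(x_i,z_i)$ with $r_i\in\cR$. If one of $x,z,x\pm z$ is zero, then $P(x,z)=0$; we omit such terms. Choose a finite set $S\subset V^\times$ containing all $x_i,z_i,x_i\pm z_i$, and so large that each $r_i$ lies in the algebra generated by the $U_y$, $y\in S$. The same identity then holds on $\st V$. Apply it to the element $\alpha$ of Theorem \ref{th:invariant}. By Theorem \ref{th:firstorder}, each $P(x_i,z_i)\alpha$ lies in $\fn=U_\alpha O$, and $\fn$ is stable under the $r_i$. Hence $\alpha\in\fn$, a contradiction.
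\end{proof}

\begin{theorem}[Vanishing of the defect]\label{th:exact}
If $\cP\neq\cR$, then $P=0$.
\end{theorem}

\begin{proof}
Congruences are now modulo $\cP$. The map $x\mapsto U_x$ satisfies the parallelogram law modulo $\cP$, so $U_{x,y}$ is $\Q$-bilinear modulo $\cP$. From (\ref{eq:three}) we get
\begin{equation}\label{eq:polar}
U_{x\inv,y\inv}=U_x\inv U_{x,y}U_y\inv\qquad(x,y\in V^\times).
\end{equation}
Let $\alpha,y\in V^\times$ and $w=\alpha\inv$. We claim that, for all $z\in V$,
\begin{equation}\label{eq:quadratic}
U_{U_z\alpha,\,y}\equiv U_{w,z}U_\alpha U_{z,y}-U_zU_\alpha U_{w,y}.
\end{equation}
This is clear for $z\in\{0,w\}$. Otherwise, (\ref{eq:U}) says that $U_z\alpha=z-\delta\inv$, where $\delta=z\inv+(w-z)\inv\neq0$. By (\ref{eq:three}),
\[
U_\delta\inv=U_{w-z}U_\alpha U_z=U_zU_\alpha U_{w-z}.
\]
Using (\ref{eq:polar}) and bilinearity, we obtain
\begin{align*}
U_{\delta\inv,y}=U_\delta\inv U_{\delta,y\inv}U_y
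&\equiv U_\delta\inv\bigl(U_z\inv U_{z,y}+U_{w-z}\inv U_{w-z,y}\bigr)\\
&=U_{w-z}U_\alpha U_{z,y}+U_zU_\alpha U_{w-z,y}\\
&\equiv U_{z,y}-U_{w,z}U_\alpha U_{z,y}+U_zU_\alpha U_{w,y}.
\end{align*}
In the last line we used $U_{w-z}\equiv U_w-U_{w,z}+U_z$. This proves (\ref{eq:quadratic}).

The right hand side of (\ref{eq:quadratic}) is quadratic in $z$ modulo $\cP$. Hence $v:=P(x,z)\alpha$ satisfies $U_{v,y}\in\cP$ for all $y\in V^\times$. If $v\ne0$, then $\cP$ contains $U_{v,v}=2U_v$, which is invertible in $\cR$. So $v=0$.
\end{proof}

\section{Back to permutation groups}\label{sec:main}

\subsection{Moufang sets}

\begin{proof}[Proof of Theorem \ref{th:main}]
Suppose that $P$ does not vanish identically on $V$. By Theorems \ref{th:dichotomy} and \ref{th:cut}, the Hua space $\st(\st V)$ has a cut. By Theorems \ref{th:proper} and \ref{th:exact}, $P$ vanishes on $\st(\st V)$, and hence on $V$. This is a contradiction.
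\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that, for infinitely many primes $p$, there is a Hua space over $\bF_p$ on which $P$ does not vanish identically. A non-principal ultraproduct of these is a Hua space over $\Q$ with the same property, contrary to Theorem \ref{th:main}. So there is a prime $p_0\ge5$ such that $P=0$ in every Hua space of characteristic $0$ or $p\ge p_0$. In these spaces $U_{x,y}$ is biadditive. By Theorem \ref{th:known}, every special Moufang set with abelian root groups of such a characteristic comes from a Jordan division algebra. In particular, every proper one does.
\end{proof}

\subsection{Sharply $3$-transitive groups}

\begin{proof}[Proof of Theorem B]
The stabilizer $\bfG_\infty$ is $2$-transitive on $\cX\setminus\{\infty\}$, so its abelian normal subgroup $V$ is simply transitive there. The conjugates of $V$ are the root groups of a Moufang set. We use the notation of Section \ref{sec:hua}.

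The stabilizer $\bfG_{0,\infty}$ acts on $V$ by automorphisms, and simply transitively on $V^\times$. Its element sending $1$ to $-1$ is an involution. Any involution $\nu\in\bfG_{0,\infty}$ fixes all $y+\nu y$, and so equals $-\id$. Thus $-\id$ is the unique involution of $\bfG_{0,\infty}$. It commutes with the maps $\mu_a$, since these normalize $\bfG_{0,\infty}$. Hence the Moufang set is special, and by the preceding proof $(V,U,1)$ is a Jordan division algebra.

Put $a\circ b=U_{a,1}b$, which is twice the Jordan product of $a$ and $b$. Let $a,b\in V^\times$. By (\ref{eq:polar}), which is valid in every characteristic, we have $U_a(a\inv\circ y)=a\circ y$ for all $y$. So $U_aU_b$ and $U_bU_a$ both send $a\inv\circ b\inv$ to $a\circ b$. If $a\circ b\ne0$, these two elements of $\bfG$ agree on three points, and hence are equal. If $a\circ b=0$, then $a\circ(b\pm1)\ne0$. In this case $U_a$ commutes with $U_{b\pm1}$, and hence with $U_b=\frac12(U_{b+1}+U_{b-1})-\id$.

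Therefore all multiplication operators $\frac12U_{a,1}$ commute. The Jordan algebra is then associative, so it is a field $\bF$, and the root groups generate $\mathrm{PSL}_2(\bF)$.

Finally, let $g\in\bfG$. After composition with an element of $\mathrm{PGL}_2(\bF)$, it fixes $0,1,\infty$ and still permutes the root groups. It is then additive and commutes with $\mu_1$, hence with inversion. By (\ref{eq:U}) it preserves squares, so it is an automorphism of $\bF$. Thus $g\in\mathrm{P\Gamma L}_2(\bF)$.
\end{proof}

\appendix

\section{Ultraproducts of Hua spaces}\label{app:ultra}

\subsection{Ultrapowers}
Fix a non-principal ultrafilter on the positive integers; ``for almost all $n$'' refers to it. For a Hua space $V$, the ultrapower $\st V$ is the space of sequences in $V$, modulo those that vanish for almost all $n$. A non-zero class has a representative without zero terms, and it is inverted componentwise. The axioms (H1)--(H3) pass to $\st V$, and its Hua maps act componentwise. The constant sequences form a copy of $V$. (For general Moufang sets, see \cite{Gr24}, Section 2.)

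A subspace $N\subset V$ defines a subspace $\st N\subset\st V$. The class of $(x_n)$ lies outside $\st N$ if and only if $x_n\notin N$ for almost all $n$. If $(N_k)$ is an increasing sequence of proper subspaces, then $\bigcup_k\st N_k$ is proper, since it omits the class of any sequence with $x_n\notin N_n$. If $N$ is a cut, then so is $\st N$, and $(\st N)^\perp=\st(N^\perp)$. Spans in $\st V$ are ordinary spans over the prime field.

\subsection{Varying the characteristic}
In the same way one forms the ultraproduct of Hua spaces $V_n$ of pairwise distinct prime characteristics. Every non-zero integer is invertible on all but finitely many $V_n$. So the ultraproduct is a vector space over $\Q$, and (H1) holds for all $t\in\Q^\times$. Hence it is a Hua space over $\Q$. If $P(x_n,z_n)\alpha_n\ne0$ for all $n$, then the classes $x,z,\alpha$ of these sequences satisfy $P(x,z)\alpha\neq0$.

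\end{document}
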